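# Universal enrichment: near-optimal exponential convergence for elliptic systems on polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider coercive second-order systems with piecewise analytic data on a polytope in $\mathbb R^d$, allowing cracks, interfaces and mixed boundary conditions. We construct explicit conforming spaces on a fixed mesh for which the Galerkin error with $N$ unknowns is at most
$$C\exp\big(-cN^{1/d}/(\log N)^{1-1/d}\big).$$
The known $hp$ rates are $\exp(-cN^{1/3})$ for $d=2$ and $\exp(-cN^{1/5})$ for $d=3$. Our spaces use no information about the operator or its singular functions, and they have polynomially conditioned bases. The exponent $1/d$ is optimal, and for $d=2$ so is the logarithm. The proof rests on a new regularity theorem: solutions are holomorphic on sectors in logarithmic coordinates.

## 1. Introduction

### 1.1 Previous results

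Solutions of elliptic problems on polytopes are singular at vertices and edges. There are two main remedies.

**Enrichment** adds the singular functions to the trial space [1, 2]. Yemm's extended hybrid high-order method [3] recovers optimal algebraic rates in this way. It requires the singular part to lie in a known finite-dimensional space, and it excludes cracks. Exponential convergence in the degree is observed in [3] but not proved, and ill-conditioning limits the computations. In three dimensions there is a further obstacle: vertex singularities are generally not explicit, and edge singularities span an infinite-dimensional space.

**Geometric $hp$ refinement** needs no such knowledge.

- On polygons, Babuška and Guo proved the rate $\exp(-cN^{1/3})$ [4].
- On polyhedra, they put forward the rate $\exp(-cN^{1/5})$ [5]. It was proved by Schötzau, Schwab and Wihler [6, 7], using the weighted analytic regularity established by Costabel, Dauge and Nicaise for constant coefficients [8].
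- For isolated point singularities the rate is $\exp(-cN^{1/(d+1)})$ [9].

To my knowledge, these are the best rates known for general analytic data. A solution without singularities would allow $\exp(-cN^{1/d})$.

Faster methods exist when the problem reduces to functions of one variable. Examples are the reciprocal-log method of Nakatsukasa and Trefethen for planar harmonic functions [10], and the approximation by non-integer powers of Zhao and Serkh [11]. The theory in [10] assumes analytic continuation around each corner, as suggested by planar corner expansions [12].

We prove a continuation theorem of this kind for general systems in every dimension. We then use it to reduce the cost of all singularities to a logarithmic factor. The obstacle is one of approximation, so we work with the conforming Galerkin method.

### 1.2 The problem

Let $d\ge2$. Let $\mathcal T$ be a finite set of closed $d$-simplices in $\mathbb R^d$, any two of which are disjoint or meet in a common face. Let $\Omega$ be the union of their interiors. Put
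$$H=\bigoplus_{T\in\mathcal T}H^1(T;\mathbb C^m),\qquad Dv=(v,\nabla v),\qquad \|v\|=\|Dv\|_{L^2(\Omega)}.$$
For each facet $F$, belonging to $n_F\in\{1,2\}$ simplices, fix a linear subspace $\Lambda_F\subset(\mathbb C^m)^{n_F}$. Let
$$V=\{v\in H:\ \text{the traces of $v$ on $F$ lie in $\Lambda_F$ a.e., for every facet $F$}\}.$$
This covers continuity across facets, cracks, and Dirichlet, Neumann and sliding conditions. We seek $u\in V$ with
$$a(u,v):=\int_\Omega A\,Du\cdot\overline{Dv}=\int_\Omega f\cdot\overline{Dv}\qquad\text{for all }v\in V.\tag{1}$$

Fix $r,M,\gamma>0$. We assume:

- On each $T$, the matrix $A$ and the vector $f$ extend holomorphically to $T_r=\{x\in\mathbb C^d:\operatorname{dist}(x,T)<r\}$, where they are bounded by $M$.
- $\operatorname{Re}a(v,v)\ge\gamma\|v\|^2$ on $V$.

Let $\mathcal S$ be the set of solutions for all such $A$ and $f$. Constants $c,C,K$, and those implicit in $\asymp$, depend only on $\mathcal T,V,r,M,\gamma$ and may change from line to line.

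Analytic loads $g$ on a facet $F\subset T$ are included. Indeed, extend $g$ by an affine retraction of $T$ onto $F$. Then $\int_Fg\cdot\bar v=\int_T\operatorname{div}((g\cdot\bar v)\psi)$, where $\psi$ is the affine field with normal component $1$ on $F$ and $0$ on the other facets. Curved polytopes are included by pullback, if they are images of $\bigcup T$ under a homeomorphism that is an analytic diffeomorphism on each closed simplex.

### 1.3 The spaces

A *flag* is a chain of faces $F_0\subset\dots\subset F_d\in\mathcal T$ with $\dim F_j=j$. The barycentres $b_j$ of the $F_j$ span a simplex of the barycentric subdivision. We parametrise it by Duffy coordinates $t\in[0,1]^d$:
$$X(t)=b_0+\sum_{j=1}^dy_j(b_j-b_{j-1}),\qquad y_j=t_1\cdots t_j,\quad y_0=1.$$
For an integer $p\ge2$ define
$$E_p=\operatorname{span}\{t^{1+k2^{-j}}:\ k,j\in\mathbb Z,\ 0\le k\le p,\ 0\le j\le\log_2p\}.$$
Thus $E_p$ is spanned by $t$ times polynomials in $t,t^{1/2},t^{1/4},\dots$. With one tensor factor for each $t_j$, put
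$$Y_p=\big(E_p^{\otimes(d-1)}\otimes\mathbb P_p\big)\ \oplus\ \big(E_p^{\otimes(d-2)}\otimes(1-t_{d-1})\otimes1\big),$$
$$V_p=\{v\in V:\ v\circ X\in Y_p^m\text{ for every flag}\}.$$
These spaces depend only on the mesh and the essential boundary conditions. Their dimension satisfies
$$N=\dim V_p\le Cp^d(\log p)^{d-1}.$$

### 1.4 Results

**Theorem 1 (convergence).** *The Galerkin solution $u_p\in V_p$ of (1) satisfies*
$$\|u-u_p\|\le Ce^{-cp}\le C\exp\Big(-c'\frac{N^{1/d}}{(\log N)^{1-1/d}}\Big).$$

The bound $Ce^{-cp}$ then also holds for any larger conforming space, such as piecewise polynomials enriched by $V_p$.

To state optimality, let $\mathsf d_N=\inf_W\sup_{u\in\mathcal S}\operatorname{dist}_H(u,W)$ be the Kolmogorov width, where $W$ ranges over the $N$-dimensional subspaces of $H$.

**Theorem 2 (optimality).**

*(a) In every dimension, $\mathsf d_N\ge c\exp(-CN^{1/d})$. This holds even if $A$ is fixed and only $f$ varies.*

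*(b) Let $d=2$ and $m=1$. Let $\mathcal T$ be the triangle with vertices $(0,0),(2,0),(0,2)$, with Dirichlet conditions on its two legs only. If $r,\gamma$ are small enough and $M\ge2$, then for $N\ge2$*
$$c\exp\big(-C\sqrt{N/\log N}\big)\le\mathsf d_N\le C\exp\big(-c\sqrt{N/\log N}\big).$$

The numbers of unknowns needed for accuracy $e^{-L}$ compare as follows.

| | $hp$ methods | Theorem 1 | lower bound |
|---|---|---|---|
| $d=2$ | $L^3$ | $L^2\log L$ | $L^2\log L$ |
| $d=3$ | $L^5$ | $L^3\log^2L$ | $L^3$ |

**Theorem 3 (conditioning).** *$V_p$ has a basis, built from one-dimensional orthogonal systems and independent of $A$, for which the stiffness matrix has condition number at most $Cp^6\log^2p$.*

For the regularity theorem, write $s_j=-\log t_j$ and use the coordinates $(s,t_d)\in Q=[0,\infty)^{d-1}\times[0,1]$. We write $|\sigma|=\sum_j\sigma_j$.

**Theorem 4 (holomorphy on sectors).** *There is $\kappa>0$ with the following property. For every $u\in\mathcal S$, every flag and every $(\sigma,\theta)\in Q$, the function $u\circ X$ extends holomorphically to*
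$$|s_j-\sigma_j|<\kappa(1+\sigma_j)\quad(1\le j<d),\qquad|t_d-\theta|<\kappa,$$
*and is bounded there by $Ce^{K|\sigma|}$.*

Classical weighted analytic regularity corresponds to the radii $\kappa$ in place of $\kappa(1+\sigma_j)$. Covering $0\le s_j\le p$ then takes about $p$ discs, which are the geometric layers of the $hp$ method. With Theorem 4, about $\log p$ discs suffice.

The optimal power of the logarithm for $d\ge3$ remains open. All results concern numbers of unknowns and assume exact integration.

## 2. Coordinates

Let $\lambda_\nu$ be the hat function of a vertex $\nu$ of $\mathcal T$. Given a flag, number the vertices so that $F_j=\operatorname{conv}(\nu_0,\dots,\nu_j)$. With $y_{d+1}=0$ we have $X=\sum_j(y_j-y_{j+1})b_j$. Hence
$$\lambda_{\nu_k}\circ X=y_k\,q_k(t),\qquad \tfrac1{d+1}\le q_k\le1\ \text{ on }[0,1]^d,\tag{2}$$
where $q_k$ is a polynomial.

In the coordinates $(s,t_d)$,
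$$dx\asymp y_{d-1}^2\,d\mu,\qquad d\mu:=y_1\cdots y_{d-2}\,ds\,dt_d.\tag{3}$$
The density of $\mu$ does not depend on $(s_{d-1},t_d)$. Since $-\partial_{s_j}=\sum_{k\ge j}y_k\partial_{y_k}$ and $\partial_{t_d}=y_{d-1}\partial_{y_d}$,
$$|\nabla v|\asymp\sum_{j<d}\frac{|\partial_{s_j}v|}{y_j}+\frac{|\partial_{t_d}v|}{y_{d-1}}.\tag{4}$$
In particular, members of $Y_p$ are Lipschitz functions of $x$.

Put $[v]^2=|\nabla v|^2+|v|^2/y_{d-2}^2$. Then
$$\int_\Omega[v]^2\asymp\|v\|^2\qquad(v\in H).\tag{5}$$
For $d=2$ this is trivial. For $d\ge3$, extend $v$ from a barycentric simplex to $H^1(\mathbb R^d)$ and apply Hardy's inequality in the three variables $y_{d-2}\ge y_{d-1}\ge y_d$.

Collecting all flags, we identify $v$ with a single function of $t$ taking values in $Z=(\mathbb C^m)^{\text{flags}}$. A scalar function of $t$ is regarded as a function on $\Omega$ by using the same formula for all flags.

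For $1\le j\le d$, let $\iota_j$ be the involution on flags that changes only $F_{j-1}$. Two flags related by $\iota_j$ have the same $X$ on $\{t_j=1\}$. Let $\Lambda_j\subset Z$ be the fixed space of $\iota_j$.

On $\{t_d=0\}$, the map $X$ parametrises part of $F_{d-1}$ and does not depend on $F_d$. Let $\Lambda_0\subset Z$ be the subspace defined by imposing $\Lambda_{F_{d-1}}$ for each chain $F_0\subset\dots\subset F_{d-1}$.

A function that is $H^1$ on every barycentric simplex belongs to $V$ exactly when
$$v\in\Lambda_j\ \text{ on }\{t_j=1\}\quad(1\le j\le d),\qquad v\in\Lambda_0\ \text{ on }\{t_d=0\}.\tag{6}$$

Finally, coercivity implies the Legendre–Hadamard condition with constant $\gamma$. So $u$ is smooth inside each $T$.

## 3. Proof of Theorem 4

We deform the domain by maps that preserve every face, and then make the parameters complex. This combines the parameter trick for analyticity [13] with exterior complex scaling [14]. Complex scaling of the logarithmic radius has been used as an absorbing layer at planar corners [15].

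The point here is to scale *isotropically about each individual point* of a face. This changes the form $a$ only slightly, whereas scaling only the distance to an edge would not.

### 3.1 Two deformations

For a vector $\tau=(\tau_\nu)$ indexed by the vertices, let
$$\Psi_\tau(x)=\frac{\sum_\nu e^{\tau_\nu}\lambda_\nu(x)\,\nu}{\sum_\nu e^{\tau_\nu}\lambda_\nu(x)}.$$
For real $\tau$ this maps every face analytically onto itself, with inverse $\Psi_{-\tau}$.

Let $z$ lie in the relative interior of a face $F$ of dimension less than $d$. The hat functions are Lipschitz on the compact polyhedron $\bigcup T$. So there is $\eta_0\in(0,1]$, depending only on $\mathcal T$, such that whenever
$$0<R\le\eta_0\min_{\nu\in F}\lambda_\nu(z),$$
the hat functions of all vertices of $F$ are positive on $\overline{B(z,R)}\cap\bigcup T$. Every face meeting this ball then contains $F$, and coincides in the ball with a cone with vertex $z$. Put
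$$\rho(x)=\min(|x-z|/R,\,1),\qquad\Phi_\zeta(x)=z+\rho(x)^\zeta(x-z),\qquad\beta=\tfrac{d-2}2.$$
For real $\zeta>-1$, the homeomorphism $\Phi_\zeta$ maps every face onto itself and is locally bi-Lipschitz away from $z$.

**Lemma 5.** *There are $\varepsilon\in(0,\frac15)$ and $C$, independent of $z$ and $R$, and a function $B$ with $\|B\|_{L^2(\Omega)}\le C$, such that the following holds. For almost every $x\in\Omega$, the function*
$$W_x(\tau,\zeta)=\rho(x)^{\beta\zeta}\,u\big(\Psi_\tau(\Phi_\zeta(x))\big)$$
*extends holomorphically from real parameters to the polydisc $|\tau_\nu|,|\zeta|<\varepsilon$, with $|W_x|\le B(x)$.*

*Proof.* For real $\tau$, composition with $\Psi_\tau$ is an automorphism of $V$. So $u\circ\Psi_\tau$ solves (1) with data $A_\tau,f_\tau$ given by the change of variables formula. For small complex $\tau$, these data are bounded and jointly holomorphic in $\tau$ and $x\in T_{r/2}$, and $A_0=A$.

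For real $\zeta$ let $\Gamma_\zeta v=\rho^{\beta\zeta}\,v\circ\Phi_\zeta$. Write $e=(x-z)/|x-z|$. In the ball,
$$\Phi_\zeta'=\rho^\zeta(I+\zeta ee^T),\qquad\det\Phi_\zeta'=(1+\zeta)\rho^{d\zeta}.$$
If $w=\Gamma_\zeta v$, the chain rule gives
$$(\det\Phi_\zeta')^{1/2}\,(Dv)\circ\Phi_\zeta=G_\zeta w.\tag{7}$$
Here $G_\zeta w=Dw$ outside the ball. Inside it, componentwise,
$$G_\zeta w=(1+\zeta)^{1/2}\Big(\rho^\zeta w,\ (I+\zeta ee^T)^{-1}\Big(\nabla w-\beta\zeta\frac{w\,e}{|x-z|}\Big)\Big).$$
The choice of $\beta$ has removed all powers of $\rho$ from the gradient term.

For complex $|\zeta|\le\frac14$, this formula defines a uniformly bounded holomorphic family of operators $H\to L^2$. For the first entry, use $|\rho^\zeta|\le1+|x-z|^{-1/4}$ and the Sobolev embedding. For the second, use Hardy's inequality if $d\ge3$, and $\beta=0$ if $d=2$.

Let $\zeta$ be real with $|\zeta|\le\frac14$. By (7), $\Gamma_\zeta^{-1}$ is bounded on $H$. It preserves the trace conditions, since these can be checked away from $z$. Moreover $\Gamma_\zeta=\Gamma_{\zeta'}^{-1}$ when $(1+\zeta)(1+\zeta')=1$. So $\Gamma_\zeta$ is an automorphism of $V$ for real $|\zeta|\le\frac15$.

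For small real parameters, $w=\Gamma_\zeta(u\circ\Psi_\tau)$ therefore solves
$$\int_\Omega(A_\tau\circ\Phi_\zeta)\,G_\zeta w\cdot\overline{G_{\bar\zeta}v}=\int_\Omega(f_\tau\circ\Phi_\zeta)\cdot\overline{G_{\bar\zeta}v}\qquad(v\in V).\tag{8}$$
For complex $|\zeta|\le\frac14$ we have
$$|\Phi_\zeta(x)-x|\le R|\zeta|\,\rho^{3/4}|\log\rho|\le C|\zeta|.$$
Thus (8) makes sense for small complex parameters, using the extension of the data from the simplex containing $x$. Both sides are holomorphic in $(\tau,\zeta)$, with bounds independent of $z$ and $R$.

At $(\tau,\zeta)=0$ the left side is $a(w,v)$. By Cauchy's estimate it remains coercive, with constant $\gamma/2$, on a polydisc of fixed radius $2\varepsilon$. By the Lax–Milgram lemma, the solution of (8) is a bounded holomorphic $V$-valued function there.

Its Taylor coefficients satisfy $\|w_\alpha\|\le C(2\varepsilon)^{-|\alpha|}$. Put $B=\sum_\alpha\varepsilon^{|\alpha|}|w_\alpha|$, so that $\|B\|_{L^2}\le C$. Where $B(x)<\infty$, the series $\sum_\alpha w_\alpha(x)(\tau,\zeta)^\alpha$ is holomorphic and bounded by $B(x)$. For almost every $x$ it equals $W_x$ at all rational parameters, and hence, by continuity, at all real ones. ∎

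### 3.2 Pointwise estimates

Fix a flag with $F_d=T$. In Steps 1–3 we also use $s_d=-\log t_d$, and regard $X$ and $U=u\circ X$ as functions on $[0,\infty)^d$.

Extend the barycentric coordinates of $T$ affinely to $\mathbb C^d$. Define
$$\tau(x',x)_\nu=\log\frac{\lambda_\nu(x')}{\lambda_\nu(x)}\quad\text{for }\nu\in T,$$
and set the other entries to zero. For real $x,x'$ in the interior of $T$ we have $\Psi_{\tau(x',x)}(x)=x'$.

Fix $\sigma\in[0,\infty)^d$. Let $x_0=X(\sigma)$, and evaluate all $y_j$ at this point, so that $y_d=e^{-|\sigma|}$. Let $\eta>0$ be a small constant. The constants in $O(\eta)$ below do not depend on $\eta$.

For any admissible $z$ and $R$, we can choose a point $x$ for which Lemma 5 holds and
$$|x-x_0|<\eta y_d,\qquad B(x)\le C(\eta y_d)^{-d/2}.\tag{9}$$
By (2), $\lambda_\nu(x_0)/\lambda_\nu(x)=1+O(\eta)$ for all $\nu\in T$.

**Step 1: a fixed radius.** Take any admissible $z,R$. For complex $s$ with $|s_j-\sigma_j|<\eta$, (2) gives $\tau(X(s),x)=O(\eta)$. So $W_x(\tau(X(s),x),0)$ is a holomorphic extension of $U$ to this polydisc. It is bounded by $Ce^{d|\sigma|/2}$.

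**Step 2: a large radius in one variable.** Fix $i$ and choose
$$z=b_0+\sum_{1\le j<i}y_j(b_j-b_{j-1}),\qquad R=\eta y_{i-1}.$$
By (2), $z$ lies in the relative interior of $F_{i-1}$, and $\lambda_\nu(z)\ge y_{i-1}/(d+1)$ for $\nu\in F_{i-1}$. So $R$ is admissible.

Choose $x$ as in (9). Then $|x-z|\asymp|x_0-z|\asymp y_{i-1}e^{-\sigma_i}$. If $\sigma_i$ exceeds a constant $\sigma_*(\eta)$, it follows that $\rho(x)=e^{-L}$ with $\sigma_i/2\le L\le2\sigma_i$.

For complex $|\zeta|<\varepsilon$ consider the two points
$$x_0(\zeta)=z+e^{-L\zeta}(x_0-z)=X(\sigma+L\zeta e_i),\qquad\Phi_\zeta(x)=z+e^{-L\zeta}(x-z),$$
where $e_i$ is the $i$th unit vector. We claim that $\tau(x_0(\zeta),\Phi_\zeta(x))=O(\eta)$.

- If $\nu\notin F_{i-1}$, then $\lambda_\nu(z)=0$. The factor $e^{-L\zeta}$ cancels, and the ratio of barycentric coordinates is $\lambda_\nu(x_0)/\lambda_\nu(x)=1+O(\eta)$.
- If $\nu\in F_{i-1}$, both coordinates equal $\lambda_\nu(z)(1+O(\eta))$, because both points lie within $CR$ of $z$.

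Now fix $\eta$ small enough. The function
$$\zeta\mapsto e^{L\beta\zeta}\,W_x\big(\tau(x_0(\zeta),\Phi_\zeta(x)),\zeta\big)$$
is holomorphic for $|\zeta|<\varepsilon$ and bounded by $Ce^{K|\sigma|}$. For real $\zeta$ it equals $U(\sigma+L\zeta e_i)$. Cauchy's estimate, together with Step 1 when $\sigma_i\le\sigma_*$, gives
$$|\partial_i^kU(\sigma)|\le C^{k+1}k!\,(1+\sigma_i)^{-k}e^{K|\sigma|}\qquad(k\ge0).\tag{10}$$

**Step 3: all variables at once.** We use Bernstein's argument for separately analytic functions. Rescale the box $\prod_j[\sigma_j,2\sigma_j+1]$ to $[-1,1]^d$. By (10), every one-variable section of $U$ extends to a fixed Bernstein ellipse, with bound $M_\sigma=Ce^{2K|\sigma|}$.

So there is a fixed $\varrho>1$ such that the Chebyshev coefficient of $U$ with multi-index $\alpha$ is at most $CM_\sigma\varrho^{-\alpha_i}$ for every $i$. It is therefore at most $CM_\sigma\varrho^{-|\alpha|/d}$, and the Chebyshev series converges on a fixed polyellipse. After enlarging $K$, we conclude that $U$ is holomorphic and bounded by $Ce^{K|\sigma|}$ on
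$$|s_j-\sigma_j|<\kappa(1+\sigma_j),\qquad1\le j\le d.\tag{11}$$

**Step 4: continuation to $t_d=0$.** Return to the variables $(s,t)\in Q$, with $t=t_d$. We use the linear Cauchy–Kovalevskaya theorem in the following form, which the method of majorants provides [16, Ch. 1].

> Consider $\partial_t^2U=\sum_{|\alpha|+k\le2,\ k\le1}B_{\alpha k}\partial_s^\alpha\partial_t^kU+g$ on a polydisc of radius $\kappa_1$ about $(s^0,t^0)$, with holomorphic coefficients bounded by $B_1$. Suppose that $g$ and the Cauchy data on $t=t^0$ are holomorphic there and bounded by $M_1$. Then the unique holomorphic solution exists on a polydisc of radius $\kappa_2$ and is bounded by $C_2M_1$. The constants $\kappa_2,C_2$ depend only on $\kappa_1,B_1,d,m$.

The independence of $\kappa_2$ from $M_1$ follows from linearity.

In our coordinates,
$$y_{d-1}\nabla=\sum_{j<d}c_j\,\partial_{s_j}+\xi\,\partial_t,\qquad\xi=\nabla y_d-t\nabla y_{d-1},$$
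where the $c_j$ are polynomials in $t_1,\dots,t_{d-1}$. Multiply the differential equation for $u$ by $y_{d-1}^2$. Its coefficients and right side become bounded holomorphic functions of $(t_1,\dots,t_d)$ on a fixed complex neighbourhood $\mathcal N$ of $[0,1]^d$.

Up to sign, the coefficient of $\partial_t^2$ is the principal symbol at $\xi$, and $|\xi|\ge c$ on the cube. By the Legendre–Hadamard condition, this coefficient is uniformly invertible after shrinking $\mathcal N$. If $|s_j-\sigma_j|<\kappa(1+\sigma_j)$ and $\kappa\le\frac12$, then $|e^{-s_j}-e^{-\sigma_j}|\le C\kappa$. So for small $\kappa$, all the polydiscs of Theorem 4 map into $\mathcal N$.

The Cauchy–Kovalevskaya theorem therefore applies with $\kappa_1=\kappa/2$ at any $(s^0,t^0)$ with $|s_j^0-\sigma_j|<\kappa(1+\sigma_j)/2$ and $t^0\in(0,1]$. By (11), the Cauchy data of $U$ are holomorphic on the required set and bounded by $C(t^0)^{-K-1}e^{K|\sigma|}$. The radius $\kappa_2$ does not depend on $t^0$.

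Choose $t^0=\kappa_2/4$. By uniqueness the local solutions fit together, and they continue $U$ to $|t-t^0|<\kappa_2$ with bound $Ce^{K|\sigma|}$. After decreasing $\kappa$, this proves Theorem 4 for $\theta\le\kappa_2/2$. For larger $\theta$ it follows from (11). ∎

## 4. Truncation near the singular set

Theorem 4 allows growth as $s\to\infty$. We now show that the region where some $s_j$ is large carries little energy. Near faces of codimension at least three we can cut $u$ off. Near faces of codimension two we must first subtract an average.

Write $s'=(s_1,\dots,s_{d-2})$. Let $P$ be the orthogonal projection of $Z$ onto $\Lambda_0\cap\Lambda_d$. For $\ell\ge0$ put
$$c_\ell(s')=P\int_\ell^{\ell+1}\!\!\int_0^1u\,dt_d\,ds_{d-1},\qquad h_\ell=(1-t_{d-1})\,c_\ell.$$

For $1\le j\le d-2$, the involution $\iota_j$ changes only a face of dimension at most $d-3$. It commutes with changes of $F_{d-1}$ and of $F_d$, so it preserves $\Lambda_0$ and $\Lambda_d$. Being unitary, it commutes with $P$, and so $P\Lambda_j\subset\Lambda_j$. Also $h_\ell=0$ on $\{t_{d-1}=1\}$. Hence **$h_\ell$ satisfies all the conditions (6).**

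**Lemma 6.** *Let $\ell\ge1$. Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,\ell]$ and to $0$ on $[2\ell,\infty)$. Put $\chi_k=\prod_{i\le k}\chi(s_i)$ and*
$$\tilde u=\chi_{d-1}(u-h_\ell)+(1-t_{d-1})\chi_{d-2}\,c_\ell.\tag{12}$$
*Then $\|u-\tilde u\|\le C(1+\ell\|\chi'\|_\infty)^2e^{-c\ell}$.*

*Proof.* **Codimension at least three.** We claim that for some $\delta>0$,
$$\int_\Omega y_{d-2}^{-2\delta}[u]^2\le C.\tag{13}$$
Let $\omega=\max(y_{d-2},\epsilon)^{-\delta}$ and $v=\omega u\in V$. We have $|\nabla\omega|\le C\delta\,\omega/y_{d-2}$. By (5), both $\omega Du$ and $\omega^{-1}D(\omega v)$ differ from $Dv$ by at most $C\delta\|v\|$ in $L^2$. Testing (1) with $\omega v$ gives
$$(\gamma-C\delta)\|v\|^2\le C\|\omega\|_{L^2}\|v\|.$$
For small $\delta$ this bounds $\|v\|$ independently of $\epsilon$. Letting $\epsilon\to0$ proves (13).

**Codimension two.** Let $\Omega_\ell=\{s_{d-1}>\ell\}$ and $\mathcal E(\ell)=\int_{\Omega_\ell}[u]^2$. For all $\ell\ge0$ and $b\ge1$ we claim that
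$$\int_{\Omega_\ell}[h_\ell]^2+\frac1{b^2}\int_{\Omega_\ell\setminus\Omega_{\ell+b}}\frac{|u-h_\ell|^2}{y_{d-1}^2}\le C\big(\mathcal E(\ell)-\mathcal E(\ell+b)\big).\tag{14}$$

By (4), $[h_\ell]\le C[c_\ell]$. By Jensen's inequality, $[c_\ell]^2$ is at most a constant times the average of $[u]^2$ over the square $(\ell,\ell+1)\times(0,1)$ in the variables $(s_{d-1},t_d)$. The measure $dx$ depends on these variables only through $e^{-2s_{d-1}}$. This bounds $\int_{\Omega_\ell}[c_\ell]^2$, and hence the first term of (14).

For the second term fix $s'$. On two sides of the square, $u$ takes values in $\Lambda_0$ and $\Lambda_d$ respectively. By the trace and Poincaré inequalities, the mean of $u$ lies within $C\|\nabla_{s_{d-1},t_d}u\|_{L^2}$ of each subspace. As $Z$ is finite-dimensional, the same holds for their intersection. Poincaré's inequality on the rectangle now gives
$$\int_\ell^{\ell+b}\!\!\int_0^1|u-c_\ell|^2\le Cb^2\int_\ell^{\ell+b}\!\!\int_0^1|\nabla_{s_{d-1},t_d}u|^2.$$
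Integrate in $s'$ with the density of $\mu$, and use (3), (4) and the identity $|c_\ell-h_\ell|/y_{d-1}=|c_\ell|/y_{d-2}$. This proves (14).

Next we apply Widman's hole-filling argument. Let $\psi(s_{d-1})$ equal $1$ up to $\ell$, decrease linearly to $0$ at $\ell+1$, and vanish afterwards. Then $v=(1-\psi)(u-h_\ell)$ belongs to $V$ and vanishes outside $\Omega_\ell$. By (14) with $b=1$,
$$\int_{\Omega_\ell}[u-v]^2\le C\big(\mathcal E(\ell)-\mathcal E(\ell+1)\big).$$
Coercivity and the identity $a(v,v)=\int f\cdot\overline{Dv}-a(u-v,v)$ give
$$\|v\|^2\le C|\Omega_\ell|+C\int_{\Omega_\ell}[u-v]^2.$$
Since $|\Omega_\ell|\le Ce^{-2\ell}$, we obtain $\mathcal E(\ell)\le C(\mathcal E(\ell)-\mathcal E(\ell+1))+Ce^{-2\ell}$. Equivalently, $\mathcal E(\ell+1)\le(1-1/C)\mathcal E(\ell)+e^{-2\ell}$. Hence
$$\mathcal E(\ell)\le Ce^{-c\ell}.\tag{15}$$

**Conclusion.** With $w=(1-\chi(s_{d-1}))(u-h_\ell)$ we have
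$$u-\tilde u=(1-\chi_{d-2})u+\chi_{d-2}w,\qquad|\nabla\chi_{d-2}|\le C\|\chi'\|_\infty/y_{d-2}.$$
The first term is supported where $y_{d-2}\le e^{-\ell}$, so (13) bounds it. By (14) with $b=\ell$ and (15), $\|w\|\le C(1+\ell\|\chi'\|_\infty)e^{-c\ell}$. Then (5) bounds the second term. ∎

## 5. Proof of Theorem 1

By Céa's lemma it suffices to approximate $u$ from $V_p$, and we may assume $p$ is large. We use integers $n$ and $\ell=2^J$ with $d+3\le n\le p/2$ and $\ell\le p$. They are chosen at the end, and no constant depends on them.

**A dyadic partition of unity.** Take a smooth Ehrenpreis cutoff $\Theta:[0,1]\to[0,1]$ with
$$\Theta=0\text{ on }[0,e^{-2}],\qquad\Theta=1\text{ on }[e^{-1},1],\qquad|\Theta^{(l)}|\le(Cn)^l\quad(l\le n).$$
It is obtained by convolving a step function with $n$ copies of a mollifier of width $c/n$. Put $\varphi_0=\Theta$ and $\varphi_j(x)=\Theta(x)-\Theta(x^2)$ for $j\ge1$. The identity
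$$\frac{d^l}{dx^l}\Theta(x^2)=\sum_{i\le l/2}\frac{l!}{i!\,(l-2i)!}(2x)^{l-2i}\Theta^{(l-i)}(x^2)$$
and the bound $l!/(l-2i)!\le(l\,n)^i$ give $|\varphi_j^{(l)}|\le(Cn)^l$ for $l\le n$. By telescoping,
$$\chi(s):=\Theta(e^{-s/\ell})=\sum_{j=0}^J\varphi_j(e^{-s/2^j}).$$
This $\chi$ is admissible in Lemma 6, and $\ell\|\chi'\|_\infty\le Cp$. On the support of the $j$th term we have $s\le2\ell$ and $1+s\ge2^{j-1}$.

**The pieces.** The two terms of (12) involve $\chi_kg$, with $(k,g)=(d-1,\,u-h_\ell)$ or $(d-2,\,c_\ell)$. In the second case we omit the variable $t_d$ below, and if $k=0$ nothing needs approximating. In both cases $g$ satisfies the conclusion of Theorem 4, with bound $Ce^{K(|\sigma|+\ell)}$.

For $\mathbf j\in\{0,\dots,J\}^k$, define on the unit cube
$$G_{\mathbf j}(x,t_d)=\prod_{i\le k}\varphi_{j_i}(x_i)\cdot\Big(\frac g{y_k}\Big)\big(-2^{j_1}\log x_1,\dots,-2^{j_k}\log x_k,\ t_d\big).$$
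Then
$$\chi_kg=y_k\sum_{\mathbf j}G_{\mathbf j}\big(t_1^{2^{-j_1}},\dots,t_k^{2^{-j_k}},t_d\big).\tag{16}$$

Here we use the sectors. On the support of the cutoff factor we have $1+s_i\ge2^{j_i-1}$. So Theorem 4 makes the remaining factor of $G_{\mathbf j}$ holomorphic in $(x,t_d)$ within a distance of this support that is *independent of $\mathbf j$*. It is bounded there by $Ce^{K_1\ell}$, for a constant $K_1\ge1$. Cauchy's estimate and Leibniz's rule give, in each variable,
$$\|\partial_i^nG_{\mathbf j}\|_\infty\le Ce^{K_1\ell}(Cn)^n.\tag{17}$$

**Interpolation.** Let $I_q$ be tensor-product interpolation of degree $q$ at the Chebyshev–Lobatto points. The one-dimensional Lebesgue constant is at most $Cq$. Jackson's inequality [17, Ch. 4] states that
$$\operatorname{dist}_\infty(\phi,\mathbb P_q)\le(C/q)^n\|\phi^{(n)}\|_\infty\quad\text{on }[0,1],\qquad q\ge2n,$$
with an absolute constant $C$. Interpolating one variable at a time, we get
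$$\|G-I_qG\|_\infty\le Cq^d(C/q)^n\max_i\|\partial_i^nG\|_\infty.$$
Apply Markov's inequality to $I_{2q}G-I_qG$ and sum over $q=p,2p,4p,\dots$. With (17), this yields a constant $C_1\ge1$ such that
$$\|G_{\mathbf j}-I_pG_{\mathbf j}\|_{C^1}\le Cp^{d+2}e^{K_1\ell}(C_1n/p)^n.$$
Choose $n=\lfloor p/(eC_1)\rfloor$, and let $\ell$ be the largest power of two not exceeding $n/(2K_1)$. Then $\ell\asymp p$, and the right side is at most $Ce^{-cp}$.

**The approximant.** Replace each $G_{\mathbf j}$ in (16) by $I_pG_{\mathbf j}$, and insert the result into (12). Call this function $v_p$. Its components lie in $Y_p$.

The interpolation nodes include both endpoints. So on each face of the cube, $I_pG_{\mathbf j}$ is a combination, with scalar coefficients, of values of $G_{\mathbf j}$ on that face. Both $u-h_\ell$ and $h_\ell$ satisfy (6). Hence so does $v_p$, and $v_p\in V_p$.

There are at most $Cp^d$ indices $\mathbf j$, and $|\partial x_i/\partial s_i|\le1$. Therefore
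$$\tilde u-v_p=y_{d-1}R_1(s,t_d)+(1-t_{d-1})\,y_{d-2}R_2(s'),\qquad\|R_1\|_{C^1(Q)}+\|R_2\|_{C^1(Q)}\le Ce^{-cp}.$$
By (4), $|D(\tilde u-v_p)|\le Ce^{-cp}$ almost everywhere. With Lemma 6 this gives $\|u-v_p\|\le Ce^{-cp}$. Finally, $N\le Cp^d(\log p)^{d-1}$ implies $p\ge cN^{1/d}(\log N)^{1/d-1}$. ∎

## 6. Proof of Theorem 3

We need two one-dimensional inequalities. The first is an $L^2$ Newman inequality, cf. [18].

**Lemma 7.** *Let $a_1,\dots,a_n>0$ be distinct, and let $g\in\operatorname{span}\{e^{-a_ks}\}$. Then, with norms in $L^2(0,\infty)$,*
$$\|g'\|\le2\Big(\sum a_k\Big)\|g\|,\qquad\|g\|\le2\Big(\sum a_k^{-1}\Big)\|g'\|.$$

*Proof.* On this span, $B=-d/ds$ has eigenvalues $a_k$, and $\operatorname{Re}\langle Bg,g\rangle=|g(0)|^2/2\ge0$. In a Schur basis, $B$ is triangular with real diagonal. Hence
$$\|B\|\le\|B\|_{HS}\le\|B+B^*\|_{HS}\le\operatorname{tr}(B+B^*)=2\sum a_k.$$
The same argument applies to $B^{-1}$. ∎

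The exponents of $E_p$ are at least $1$, there are at most $Cp\log p$ of them, and their sum is at most $Cp^2$. For $1\le i<d$, let $L_i^2$ be the space $L^2((0,\infty),e^{-(d-1-i)s}ds)$. These weights are the factors of $\mu$. Apply Lemma 7 to $e^{-(d-1-i)s/2}g$. For $g\in E_p$, regarded as a function of $s$, this gives
$$\|g'\|_{L_i^2}\le Cp^2\|g\|_{L_i^2},\qquad\|g\|_{L_{d-1}^2}\le Cp\log p\,\|g'\|_{L_{d-1}^2}.\tag{18}$$

**The basis.** In variable $i<d$, take an $L_i^2$-orthonormal basis of $E_p$ in which all members but one vanish at $t_i=1$. In the variable $t_d$, take the Gauss–Lobatto nodal basis of $\mathbb P_p$, divided by the square roots of the quadrature weights. This is a Riesz basis in $L^2(0,1)$, uniformly in $p$. Tensor products as in the definition of $Y_p$ give a basis $\{\phi\}$ of $Y_p$.

On each face of the cube occurring in (6), the nonzero restrictions of the $\phi$ are linearly independent. So $v=\sum_\phi z_\phi\phi$, with $z_\phi\in Z$, belongs to $V_p$ exactly when each $z_\phi$ lies in the spaces $\Lambda_j$ of all faces on which $\phi$ does not vanish identically. Choosing an orthonormal basis of each such intersection gives a basis of $V_p$.

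**The estimates.** Write $v=v_1+(1-t_{d-1})v_2$ according to the two summands of $Y_p$. By (3), the coefficient vector $z$ of $v$ satisfies
$$|z|\asymp\|v_1/y_{d-1}\|_{L^2}+\|v_2/y_{d-2}\|_{L^2}.$$
By (4), (18) and the $L^2$ Markov inequality for $\mathbb P_p$, we have $\|v\|\le Cp^2|z|$.

Conversely, let $w=v-v_2=v_1-t_{d-1}v_2$. As a function of $t_{d-1}$, each component of $w$ lies in $E_p$. Also $\partial_{s_{d-1}}w=\partial_{s_{d-1}}v$. So (3), (4) and (18) give
$$\|w/y_{d-1}\|_{L^2}\le Cp\log p\,\|v\|.$$
By (5), the same bound holds for $v_2/y_{d-2}=(v-w)/y_{d-2}$. It then holds for $v_1/y_{d-1}=w/y_{d-1}+v_2/y_{d-2}$. Thus
$$\frac{c\,|z|}{p\log p}\le\|v\|\le Cp^2|z|.$$
Boundedness and coercivity of $a$ complete the proof. ∎

## 7. Proof of Theorem 2

**(a)** Consider the polynomials of degree at most $n$ on one simplex $T$ that vanish on $\partial T$, extended by zero. For large $n$ they form a subspace of $V$ of dimension at least $cn^d$. Each such $u$ solves (1) with $f=A\,Du$. The standard growth estimate for polynomials gives $\sup_{T_r}|Du|\le C^n\|u\|$.

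So $\mathcal S$ contains the ball of radius $C^{-n}$ in this subspace. If $cn^d>N$, this ball contains a vector of norm $C^{-n}$ orthogonal to any given $N$-dimensional space. This proves (a).

**(b)** The upper bound follows from Theorem 1. For the lower bound, we show that accuracy $C^{-n}$ requires dimension at least $cn^2\log n$, for large $n$.

*A family of solutions.* Given $\alpha\ge2$, let $j$ be an integer nearest to $\alpha/2$, and put $\omega=j\pi/\alpha\in[\pi/4,3\pi/4]$. For $b\in[\frac12,1]$, the function
$$u_{\alpha,b}(x,y)=\operatorname{Im}\,(x+be^{i\omega}y)^\alpha$$
vanishes on both legs of the triangle. It solves the uniformly elliptic equation
$$b^2u_{xx}-2b\cos\omega\,u_{xy}+u_{yy}=0.$$
Its conormal derivative on the hypotenuse is holomorphic on a fixed neighbourhood and bounded there by $C^\alpha$. So $C^{-\alpha}u_{\alpha,b}\in\mathcal S$.

*The exponents.* Take all $\alpha\in[3,n-1]$ with $\log(1+\alpha)\in\frac2n\mathbb Z$. Rationals with denominator at most $n$ are $n^{-2}$-separated. So we can move each $\alpha$ by at most $2n^{-3}$ to put it at distance at least $n^{-3}$ from all of them. The resulting set $\mathcal A$ has $\asymp n\log n$ elements, and the numbers $\log(1+\alpha)$ are $1/n$-separated.

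*Independence of monomials.* We work in $\mathcal H=L^2((0,1)^2,\,x\,dx\,d\xi)$. By the Cauchy determinant formula [18], the distance in $L^2(x\,dx)$ from $x^\alpha$ to the span of the other powers with exponents in $\mathcal A$ is
$$(2\alpha+2)^{-1/2}\prod_{\alpha'\ne\alpha}\frac{|\alpha-\alpha'|}{\alpha+\alpha'+2}\ \ge\ (2n+2)^{-1/2}\prod_{l\ge1}\tanh^2\frac l{2n}\ \ge\ C^{-n}.$$
The last step uses the integrability of $\log\tanh$ on $(0,\infty)$. The same formula gives the lower bound $C^{-n}$ for the powers $\xi,\dots,\xi^n$ in $L^2(d\xi)$. So each of the functions
$$x^\alpha\xi^k,\qquad\alpha\in\mathcal A,\ 1\le k\le n,\tag{19}$$
has distance at least $C^{-n}$ in $\mathcal H$ from the span of the others. There are only polynomially many of them. Hence there is $C_0$ such that they stay linearly independent when each is perturbed by at most $C_0^{-n}$.

*Extracting the monomials.* Substitute $y=\eta x\xi$, with a constant $\eta\le\frac12$ to be chosen. Then
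$$u_{\alpha,b}=x^\alpha\sum_{k\ge1}h_k\,(b\eta\xi)^k,\qquad h_k=\binom\alpha k\sin k\omega,\qquad|h_k|\le2^n.$$
For $1\le k\le n$, the separation of $\alpha$ from the rationals gives $|\sin k\omega|\ge n^{-4}$. When the numbers $|\alpha-i|$, $0\le i<k$, are sorted, they are at least $n^{-3},\frac12,\frac22,\dots,\frac{k-1}2$. So $|\binom\alpha k|\ge n^{-4}2^{-n}$, and $|h_k|\ge C^{-n}$.

Let $b_0,\dots,b_{2n}$ be equispaced in $[\frac12,1]$, and fix $k\le n$. Let $w_l$ be the coefficient of $b^k$ in the $l$th Lagrange polynomial for these nodes. Then
$$\sum_lw_lb_l^i=\delta_{ik}\quad(0\le i\le2n),\qquad\sum_l|w_l|\le\sum_l\frac{(8n)^{2n}}{l!\,(2n-l)!}\le C^n.$$
Consequently, on $(0,1)^2$,
$$\Big|\frac1{h_k\eta^k}\sum_lw_l\,u_{\alpha,b_l}-x^\alpha\xi^k\Big|\le(C\eta)^n,$$
with $C$ independent of $\eta$. Fix $\eta$ so that the right side is at most $\frac12C_0^{-n}$.

Thus each function in (19) lies within $\frac12C_0^{-n}$ of a combination of members of $\mathcal S$ whose coefficients have absolute sum at most $C^n$. The substitution $y=\eta x\xi$ is a bounded linear map from $L^2(T)$ to $\mathcal H$.

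Suppose that a subspace $W$ approximates all of $\mathcal S$ to within $C_1^{-n}$, where $C_1$ is a sufficiently large constant. Then its image in $\mathcal H$ contains a $C_0^{-n}$-perturbation of every function in (19). So $\dim W\ge n|\mathcal A|\ge cn^2\log n$. Choosing $n\asymp\sqrt{N/\log N}$ with $cn^2\log n>N$ gives $\mathsf d_N\ge C_1^{-n}$. ∎
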